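\documentclass[onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb}

\newcommand{\CC}{{\mathbb{C}}}
\newcommand{\PP}{{\mathbb{P}}}
\newcommand{\EE}{{\rm E}}
\newcommand{\trans}{{\sf T}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\begin{document}

\title{Singularity of polynomials in discrete random matrices\\ and evaluation of noncommutative rational functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this article, the singularity problem for discrete random matrices is solved for arbitrary noncommutative polynomials. Every nonzero polynomial in several $N\times N$ matrices with independent nondegenerate entries, random signs for instance, is shown to be invertible with probability at least $1-N^{-1/2+o(1)}$. More generally, with the same probability, the rank of a matrix of polynomials is exactly $N$ times its inner rank. No density, no moment and no common distribution is required. For symmetric and skew-symmetric matrices the same holds up to a single obstruction, namely a skew-symmetric factor of odd dimension. The proof treats the addition of one row and one column as a finite-rank perturbation, in the manner of spiked models. The result is used to show that noncommutative rational functions can be evaluated at discrete random matrices.
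\end{abstract}

\section{Introduction}

Matrix models obtained by adding, multiplying and inverting a few independent random matrices are met in wireless communications, in free probability, and in identity testing for noncommutative formulas. Before such a model is used, the matrices to be inverted must be known to be nonsingular. When the entries have a density this is a question of algebra, since a nonzero polynomial vanishes with probability zero. For discrete entries it is a question of probability: the determinant has degree of order $N$, and the Schwartz--Zippel lemma says nothing about its zeros among sign matrices. For a single matrix with independent entries, Koml\'os \cite{KOM67} proved that the singularity probability tends to zero. The symmetric case was settled four decades later by Costello, Tao and Vu \cite{CTV06}. For random signs, both probabilities are now known to be exponentially small \cite{KKS95,TIK20,CJMS25}. These theorems extend to products of such matrices, and block matrices with uncorrelated blocks are treated in \cite{NGU15}. For a general polynomial the problem has, to our knowledge, remained open, even for the commutator $Y_1Y_2-Y_2Y_1$ of two independent sign matrices.

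The existing results on general polynomials are of two kinds. Those of the first kind require a density. Generic matrices of large enough size attain the largest conceivable rank \cite{DER17}, and rational expressions can be evaluated at complex Hermitian matrices with absolutely continuous laws \cite{COL24}. The least singular value of $P-z$ was bounded for quadratic polynomials $P$ in Ginibre matrices in \cite{COO22}, then by Han \cite{HAN26a} for all degrees, bounded densities and $z\neq P(0)$. The subsequent work on the eigenvalues of such polynomials \cite{COL26,HAN26b} also assumes Gaussian entries or bounded densities. Han \cite[Section 1.2]{HAN26a} lists the point $z=P(0)$, Bernoulli entries and adjoints as open cases, and notes that Bernoulli entries force one to overcome arithmetic and structural obstructions at once. The results of the second kind allow discrete entries but are only approximate. For matrices converging in distribution to free semicircular variables, the rank is known up to an error $o(N)$ \cite{MAI23}, which does not decide invertibility.

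One step of our approach resembles the analysis of spiked models by Couillet and Hachem \cite{COU13}, itself built on \cite{BEN11}. They view the failure of one node of a network as a perturbation of bounded rank. They factor the perturbed determinant into the unperturbed one and the determinant of a small matrix $\widehat H$ of bilinear forms of the resolvent, and they show that these forms fluctuate in all Hermitian directions. A similar factorization holds for the \emph{arrival} of one node. It turns a determinant of degree of order $N$ into a polynomial of bounded degree in the new entries. Unitary invariance and central limit theorems are not available here. We replace them by an algebraic statement: the resolvent vectors which enter $\widehat H$ obey no linear relation other than those forced by symmetry, even after a small proportion of their coordinates is discarded.

The main result is Theorem \ref{th:main}, together with Corollary \ref{co:iid}. If the entries of $Y_1,\ldots,Y_g$ are independent and have no atom of mass larger than $1-\varepsilon$, then for every nonzero noncommutative polynomial $P$,
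\begin{equation*}
\PP\left[\det P(Y_1,\ldots,Y_g)=0\right]\leq C\,\frac{(\log N)^C}{\sqrt N},\qquad N\geq 3,
\end{equation*}
where $C$ depends only on $g$, $\varepsilon$ and the degree of $P$. For symmetric or skew-symmetric matrices, and for polynomials involving transposes, the same bound holds unless the determinant vanishes identically, and we determine when it does.

Several ingredients are borrowed. Following the corank along a growing sequence of minors is the strategy of \cite{CTV06}. Our anticoncentration inequality is a form of that of Meka, Nguyen and Vu \cite{MEK16}, and rests on a theorem of Kane \cite{KAN14}. Linearization and stability are classical \cite{HIG40,COH06,KIN94}. In \cite{HAN26a}, Han reduces to irreducible coefficients and shows by a net argument that normal vectors cannot be confined to a proper subspace. Theorem \ref{th:sparse} below is an exact counterpart of that step, with a different proof, since nets are of no use without moments.

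Section \ref{sec:models} reduces polynomials to linear pencils and introduces the finite-rank factorization. Section \ref{sec:main} contains the main results. Section \ref{sec:app} applies them to explicit models and to rational functions, and Section \ref{sec:concl} concludes. The lemmas are proved in the appendix.

{\it Notations:} We write $[n]=\{1,\ldots,n\}$. Vector spaces are complex, $(\cdot)^\trans$ is the transpose without conjugation, and $\adj$ is the adjugate. The components of $x\in V^n$ are $x(p)\in V$, $p\in[n]$. The constants $C,c>0$ may change from line to line. They depend only on $g$, $\varepsilon$, and the size and degree of the polynomial matrix at hand, never on its coefficients. With this convention, $\eta(r)=Cr^{-1/2}(\log(r+2))^C$. All our probability bounds are trivial in bounded dimension, so the dimension is assumed large in the proofs.

\section{Polynomial matrix models}
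\label{sec:models}

Every matrix is the sum of a symmetric and a skew-symmetric one. We therefore fix signs $\sigma_1,\ldots,\sigma_g\in\{-1,1\}$, set $\sigma_0=1$, and work with tuples $X=(X_1,\ldots,X_g)$ in
\begin{equation*}
\mathcal X_N=\{X\in(\CC^{N\times N})^g:~X_j^\trans=\sigma_jX_j \text{ for all } j\}.
\end{equation*}

\subsection{The commutator}
\label{sec:comm}
By a Schur complement, the kernel of $X_1X_2-X_2X_1$ has the same dimension as that of
\begin{equation}
\label{eq:comm}
\begin{bmatrix}0&X_1&X_2\\-X_1&0&I_N\\-X_2&-I_N&0\end{bmatrix}.
\end{equation}
This matrix is linear in $X$, but each random entry is repeated, and the constant part is singular. Moreover, if $X_1$ and $X_2$ are symmetric, then \eqref{eq:comm} is skew-symmetric, hence singular for every odd $N$. A general theorem has to account for this parity effect.

\subsection{General polynomials}
\label{sec:general}
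Let $P$ be a matrix whose entries are complex polynomials in $g$ noncommuting variables. Its \emph{inner rank} $\rho(P)$ is the least $r$ such that $P=P_1P_2$ for polynomial matrices $P_1,P_2$, where $P_1$ has $r$ columns. Thus
\begin{equation}
\label{eq:upper}
\rank P(X)\leq N\rho(P)
\end{equation}
for every $X$. A square matrix is \emph{full} if its inner rank equals its size. In particular, a nonzero polynomial is full. We use the following theorem of Cohn \cite[Chapter 7]{COH06}: the algebra of noncommutative polynomials embeds in a skew field over which every polynomial matrix $P$ has rank $\rho(P)$. Consequently $P$ has a full submatrix of size $\rho(P)$. Also, fullness is unaffected by adjoining an identity block or multiplying by an invertible polynomial matrix.

A \emph{pencil} $L=(a_0,\ldots,a_g)$ is a tuple of linear maps $a_j:V\to W$, identified with the polynomial $a_0+\sum_{j\geq1}a_jx_j$. Repeated use of Higman's identity \cite{HIG40}
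\begin{equation*}
\begin{bmatrix}\alpha+\beta\gamma&0\\0&1\end{bmatrix}=
\begin{bmatrix}1&-\beta\\0&1\end{bmatrix}
\begin{bmatrix}\alpha&\beta\\-\gamma&1\end{bmatrix}
\begin{bmatrix}1&0\\\gamma&1\end{bmatrix}
\end{equation*}
turns a full $P$ into a full pencil $L$ of size at most $C$, with $\det P(X)=\det L(X)$. For a subspace $F\subset V$, put
\begin{equation*}
LF=\sum_{j\geq0}a_jF,\qquad L^+F=\sum_{j\geq1}a_jF.
\end{equation*}
A full pencil satisfies $\dim LF\geq\dim F$ for all $F$, since otherwise the columns corresponding to $F$ would be dependent over the skew field.

We call a subspace $V_0$ \emph{expanding} if $\dim LF>\dim F$ for every nonzero $F\subset V_0$. A $k\times k$ pencil is \emph{stable} if $L\CC^k=\CC^k$ and every proper subspace is expanding. Given a full pencil, choose a minimal nonzero $F$ with $\dim LF=\dim F$. The restriction $F\to LF$ is stable, and the quotient $V/F\to W/LF$ shrinks no subspace. Iterating, we bring $L$ to a block triangular form with stable diagonal blocks. We discard the blocks which are nonzero constants, and call the others, $L^1,\ldots,L^s$, the \emph{factors} of $P$. Then
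\begin{equation}
\label{eq:factor}
\det P(X)=\theta^N\prod_{i=1}^s\det L^i(X),\qquad \theta\neq0 .
\end{equation}

\subsection{Addition of a node}
For a pencil $L$ and $n\leq N$, let $L_n:V^n\to W^n$ be its value at the upper left $n\times n$ corners of the $X_j$, that is,
\begin{equation*}
(L_nx)(p)=a_0x(p)+\sum_{q\leq n}\sum_{j\geq1}X_j(p,q)\,a_jx(q).
\end{equation*}
Up to the order of rows and columns, $L_N=L(X)$. Setting $t_{pj}=X_j(p,n+1)$ for $p\leq n$, we have $L_{n+1}=M(t)$, where
\begin{equation}
\label{eq:M}
M(t)=\begin{bmatrix}L_n&B(t)\\R(t)&D\end{bmatrix},\qquad
(B(t)v)(p)=\sum_{j\geq1}t_{pj}a_jv,\qquad
R(t)x=\sum_{p\leq n}\sum_{j\geq1}\sigma_jt_{pj}a_jx(p),
\end{equation}
and $D=a_0+\sum_{j\geq1}X_j(n+1,n+1)a_j$. For a $k\times k$ pencil, $M(t)$ is a perturbation of $M(0)$ of rank at most $2k$. If the resolvent $Q=L_n^{-1}$ exists, then, as in \cite{COU13},
\begin{equation}
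\label{eq:H}
\det M(t)=\det L_n\cdot\det\widehat H(t),\qquad \widehat H(t)=D-R(t)\,Q\,B(t)\in\CC^{k\times k}.
\end{equation}
Hence $\det M(t)$ has degree at most $2k$ in $t$, however large $n$ is. This bound persists for singular $L_n$, and for all minors of $M(t)$, since $t$ enters only $k$ rows and $k$ columns. Our task is to show that $\det M(t)$ is not identically zero, and that its leading part involves many variables.

\section{Main results}
\label{sec:main}

\subsection{Assumptions and basic facts}
Let $X$ be a random element of $\mathcal X_N$, let $\xi_{pq}=(X_1(p,q),\ldots,X_g(p,q))\in\CC^g$, and fix $\varepsilon>0$. We assume throughout:
\begin{description}
\item[{\bf A1}] The vectors $\xi_{pq}$, $p\leq q$, are independent.
\item[{\bf A2}] For $p<q$ and every affine hyperplane $\mathcal H\subset\CC^g$, $\PP[\xi_{pq}\in\mathcal H]\leq1-\varepsilon$.
\end{description}
The laws may depend on $p$, $q$ and $N$, and the diagonal may be deterministic. Assumption {\bf A2} holds if the coordinates of $\xi_{pq}$ are independent and have no atom of mass larger than $1-\varepsilon$. Both assumptions are preserved by restricting or relabeling the indices.

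The \emph{dual} of $L$ is $L^\vee=(\sigma_ja_j^\trans)_{j\geq0}$, so that $(L^\vee)_n=L_n^\trans$. Two pencils are \emph{equivalent} if $a_j'=wa_ju^{-1}$ for all $j\geq0$, with $u,w$ invertible. The following lemma is a version of Schur's lemma for stable representations \cite{KIN94}. It is proved in Appendix \ref{anx:alg}.

\begin{lemma}
\label{lm:alg}
Let $L$ be a nonconstant stable pencil of size $k$.
\begin{enumerate}
\item $L^\vee$ is stable, $\bigcap_{j\geq1}\ker a_j=0$, and $L^+\CC^k=\CC^k$.
\item If $L$ is equivalent to $L^\vee$, then it is equivalent to a pencil satisfying $L^\vee=\kappa L$ with $\kappa=\pm1$.
\item Let $L^{\oplus k}$ act on $\CC^{k\times k}$ by left multiplication. Then $\{x:\tr x=0\}$ is expanding. If $L$ is not equivalent to $L^\vee$, then $\{(x,y):\tr x+\tr y=0\}$ is expanding for $L^{\oplus k}\oplus(L^\vee)^{\oplus k}$.
\end{enumerate}
\end{lemma}

We call $L$ \emph{asymmetric} if it is not equivalent to $L^\vee$. Otherwise we always take it in the form $L^\vee=\kappa L$, and call it \emph{symmetric} if $\kappa=1$ and \emph{skew} if $\kappa=-1$.

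In the next two lemmas, $\xi=(\xi_{p,n+1})_{p\leq n}$ is the random value of the variable $t$ in \eqref{eq:M}. We say that $r$ monomials $t_{p_1j_1}\cdots t_{p_dj_d}$ are \emph{disjoint} if the $rd$ indices $p$ appearing in them are all distinct. The proofs are in Appendices \ref{anx:lo} and \ref{anx:row}.

\begin{lemma}
\label{lm:lo}
Let $\Phi(t)$ be a polynomial of degree $d\geq1$ in which $r$ disjoint monomials of degree $d$ have nonzero coefficients. Then $\PP[\Phi(\xi)=0]\leq\eta(r)$, with constants depending only on $d$ and $\varepsilon$.
\end{lemma}

\begin{lemma}
\label{lm:row}
Let $L$ be any pencil, $F\subset V$ and $e\leq\dim L^+F$. Let $x_1,\ldots,x_e\in F^n$ be deterministic. Assume that for every $S\subset[n]$ with $|S|\leq s$, the tuples $(x_1(p),\ldots,x_e(p))$, $p\notin S$, span $F^e$. Then $R(\xi)x_1,\ldots,R(\xi)x_e$ are linearly independent with probability at least $1-\eta(s)$.
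\end{lemma}

\subsection{First order behavior}
In this subsection, $L$ is a pencil from $V$ to $W$, both of dimension at most $\ell$, and $V_0\subset V$ is expanding.

\subsubsection{Dimension of the kernel}
Let $J\subset[n]$ have cardinality $n_0\leq n/(\ell+1)$. We wish to show that the space
\begin{equation}
\label{eq:K}
K=\{x\in V_0^n:~(L_nx)(p)=0\text{ for all }p\notin J\}
\end{equation}
is small, although the equations indexed by $J$ are missing. Relabel the indices so that $J=[n_0]$. For $n_0\leq i\leq n$ and $F\subset V_0$, let
\begin{equation*}
K_i(F)=\{x\in F^i:~(L_ix)(p)=0\text{ for }n_0<p\leq i\},\qquad h_i(F)=\dim K_i(F).
\end{equation*}
Since $K_i(F)\cap K_i(F')=K_i(F\cap F')$ and $K_i(F)+K_i(F')\subset K_i(F+F')$,
\begin{equation}
\label{eq:super}
h_i(F\cap F')+h_i(F+F')\geq h_i(F)+h_i(F').
\end{equation}
Let $R$ be the block row in \eqref{eq:M} for the step from $i$ to $i+1$. The elements of $K_{i+1}(F)$ with $x(i+1)=0$ form the space $K_i(F)\cap\ker R$. Moreover, the last equation confines $x(i+1)$ to $\{v\in F:a_0v\in L^+F\}$, which has dimension $\dim F-\dim LF+\dim L^+F$. Hence $|h_{i+1}(F)-h_i(F)|\leq\ell$, and for $F\neq0$,
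\begin{equation}
\label{eq:drop}
R(K_i(F))=L^+F\quad\Longrightarrow\quad h_{i+1}(F)\leq h_i(F)+\dim F-\dim LF\leq h_i(F)-1 .
\end{equation}

The relevant subspace $F$ is random and ranges over a continuum, so a union bound is not available. We select it by a random penalty. Let $\lambda$ be uniform on $[\sqrt n,2\sqrt n]$ and independent of $X$, and set
\begin{equation*}
\psi_i(F)=h_i(F)-\lambda\dim F,\qquad \Lambda_i=\max_{F\subset V_0}\psi_i(F)\geq0 .
\end{equation*}
Then $|\Lambda_{i+1}-\Lambda_i|\leq\ell$. Call step $i$ \emph{regular} if the numbers $\max_{\dim F=d}\psi_i(F)$, $0\leq d\leq\dim V_0$, differ pairwise by more than $2\ell$. Given $X$, each pair of dimensions excludes an interval of values of $\lambda$ of length at most $4\ell$. A step is therefore irregular with probability at most $C/\sqrt n$.

At a regular step, let $F$ maximize $\psi_i$ and let $F'$ maximize $\psi_{i+1}$. Then $\psi_i(F')\geq\Lambda_i-2\ell$. By \eqref{eq:super}, both $\psi_i(F\cap F')$ and $\psi_i(F+F')$ are at least $\Lambda_i-2\ell$. By regularity, both subspaces have the dimension of $F$, so that $F'=F$. The maximizer at time $i+1$ is thus known before the new node is revealed.

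Condition on $\lambda$ and on the entries with indices in $[i]$, and suppose that step $i$ is regular. If $F=0$, then $\Lambda_{i+1}=0$. Otherwise, for every nonzero linear form $\phi$ on $F$, the map $x\mapsto(\phi(x(p)))_{p\leq i}$ has, on $K_i(F)$, rank
\begin{equation}
\label{eq:rich}
h_i(F)-h_i(\ker\phi)\geq\lambda .
\end{equation}
Let $e=\dim L^+F$. We claim that generic $x_1,\ldots,x_e\in K_i(F)$ satisfy the assumption of Lemma \ref{lm:row} with $s=\lambda/2$. Fix $S$ with $|S|\leq\lambda/2$. The spanning property fails only if $\sum_m\phi_m(x_m(p))=0$ for all $p\notin S$ and some nonzero tuple of forms $(\phi_1,\ldots,\phi_e)$ on $F$. For each such tuple this is, by \eqref{eq:rich}, a linear condition of codimension at least $\lambda/2$ in $K_i(F)^e$. The tuples range over a space of dimension at most $\ell^2<\lambda/2$. The failures therefore lie in a proper subvariety, and the claim follows since there are finitely many sets $S$. By Lemma \ref{lm:row} and \eqref{eq:drop}, $\Lambda_{i+1}\leq\Lambda_i-1$ with conditional probability at least $1-\eta(\sqrt n)$.

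Let $Z$ be the number of steps at which $\Lambda_{i+1}\leq\max(\Lambda_i-1,0)$ fails. We have shown that $\EE Z\leq n\,\eta(\sqrt n)$. Since $\Lambda_{n_0}\leq\ell n_0\leq n-n_0$, we obtain $\Lambda_n\leq(\ell+1)Z$. Hence
\begin{equation*}
\EE\dim K\leq\EE\Lambda_n+2\ell\sqrt n\leq Cn^{3/4}(\log n)^C .
\end{equation*}
Finally, $\dim K$ is a function of the $n$ independent blocks $(\xi_{pq})_{p\leq q}$, $q\in[n]$. Changing one block modifies one block row and one block column, and so changes $\dim K$ by at most $2\ell$. The bounded differences inequality gives $\PP[\dim K\geq\EE\dim K+u]\leq\exp(-u^2/(2\ell^2n))$. This proves the following result.

\begin{theorem}
\label{th:first}
Assume {\bf A1}--{\bf A2}. Let $V_0$ be expanding and $|J|\leq n/(\ell+1)$. For every $\gamma>0$, the space \eqref{eq:K} satisfies $\PP[\dim K>\gamma n]\leq Ce^{-cn}$, where $C$ and $c$ also depend on $\gamma$.
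\end{theorem}

\subsubsection{Absence of sparse relations}
We now use the missing equations to remove what is left of $K$. Assume in addition that $\bigcap_{j\geq1}\ker a_j=0$. Let $J=J_1\cup J_2$, with $J_1,J_2$ disjoint and of cardinality $s=\lfloor n/(2\ell+2)\rfloor$. For $S\subset[n]$, let
\begin{equation*}
K_S=\{x\in V^n:~x(p)\in V_0\text{ for }p\notin S,\quad (L_nx)(p)=0\text{ for }p\notin S\cup J\}.
\end{equation*}
Then $\dim K_S\leq\dim K+2\ell|S|$, and neither space depends on the entries indexed by $J\times J$. Condition on all entries except those joining $J_1$ to $J_2$. By Theorem \ref{th:first}, we may suppose that $\dim K\leq\varepsilon s/8$. If $|S|\leq\delta n$ with $\delta$ small, then $\dim K_S\leq\varepsilon s/4$ and $|J_1\setminus S|\geq3s/4$.

Impose on $K_S$ the equations $(L_nx)(p)=0$, $p\in J_1\setminus S$, one after the other. Equation $p$ involves the fresh vectors $\xi_{pq}$, $q\in J_2$, and no other unrevealed entry. Suppose that the current space contains an $x$ with $x(q)\neq0$ for some $q\in J_2$. Then $(L_nx)(p)$ is a nonconstant affine function of $\xi_{pq}$. By {\bf A2}, the dimension drops with conditional probability at least $\varepsilon$.

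The probability that the final space contains a vector not vanishing on $J_2$ is thus at most the probability that a binomial variable with parameters $(\lceil3s/4\rceil,\varepsilon)$ is at most $\varepsilon s/4$. This is at most $e^{-cn}$, with $c$ independent of $\delta$. For $\delta$ small, the bound survives a union over all $S$. Covering $[n]$ by a bounded number of sets $J_2$, we obtain:

\begin{theorem}
\label{th:sparse}
Assume {\bf A1}--{\bf A2}. Let $V_0$ be expanding and $\bigcap_{j\geq1}\ker a_j=0$. There is $\delta=\delta(\ell,g,\varepsilon)>0$ such that the following holds with probability at least $1-Ce^{-cn}$. If $x\in V^n$ satisfies $x(p)\in V_0$ and $(L_nx)(p)=0$ for all $p$ outside a set of cardinality at most $\delta n$, then $x=0$.
\end{theorem}

Apply this to the pencils of Lemma \ref{lm:alg}(3), using the pair $(x,y)$ if $L$ is asymmetric, and the sum $x+y$ if $L_n^\trans=\pm L_n$. This gives:

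\begin{corollary}
\label{co:G}
Let $L$ be a nonconstant stable pencil of size $k$. There is $\delta=\delta(k,g,\varepsilon)>0$ such that the following event $\mathcal G_n$, which depends only on $L_n$, has probability at least $1-Ce^{-cn}$. Whenever $x,y\in(\CC^{k\times k})^n$ satisfy
\begin{equation*}
(L_nx)(p)=0,\qquad (L_n^\trans y)(p)=0,\qquad \tr x(p)+\tr y(p)=0
\end{equation*}
for all $p$ outside a set of cardinality at most $\delta n$, we have $x+y=0$. If $L$ is asymmetric, we have moreover $x=y=0$.
\end{corollary}

\subsection{Exact behavior}
We can now determine the rank with no error term, first for stable pencils.

\begin{theorem}
\label{th:stable}
Assume {\bf A1}--{\bf A2}, and let $L$ be a nonconstant stable pencil of size $k$. Let $\nu=1$ if $L$ is skew and $kN$ is odd, and $\nu=0$ otherwise. Then
\begin{equation*}
\PP[\dim\ker L(X)=\nu]\geq1-\eta(N).
\end{equation*}
\end{theorem}

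The main result of the article follows.

\begin{theorem}
\label{th:main}
Assume {\bf A1}--{\bf A2}, and let $P$ be a matrix of noncommutative polynomials.
\begin{enumerate}
\item Let $P$ be square. If $P$ is not full, or if $N$ is odd and $P$ has a skew factor of odd size, then $\det P$ vanishes identically on $\mathcal X_N$. In all other cases,
\begin{equation*}
\PP[\det P(X)=0]\leq\eta(N).
\end{equation*}
\item If $N$ is even, then $\PP[\rank P(X)=N\rho(P)]\geq1-\eta(N)$.
\end{enumerate}
\end{theorem}

Indeed, a skew-symmetric matrix of odd size is singular, so the first part follows from \eqref{eq:upper}, \eqref{eq:factor} and Theorem \ref{th:stable}. For the second part, apply the first to a full submatrix of size $\rho(P)$ and use \eqref{eq:upper}.

\begin{remark}
\label{rk:test}
The factors need not be computed. If $P$ is invertible at one point of $\mathcal X_N$, then it is invertible at $X$ with probability at least $1-\eta(N)$. Note also that the bounds are uniform in the coefficients and in the laws. Arbitrary normalizations and arbitrary deterministic shifts in $\mathcal X_N$ are therefore allowed.
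\end{remark}

Without symmetry constraints, the parity condition disappears.

\begin{corollary}
\label{co:iid}
Let $Y_1,\ldots,Y_g$ be $N\times N$ random matrices such that the vectors $(Y_j(p,q),Y_j(q,p))_{j\leq g}\in\CC^{2g}$ satisfy {\bf A1}--{\bf A2}. Then, for every $N$ and every polynomial matrix $P$,
\begin{equation*}
\PP[\rank P(Y)=N\rho(P)]\geq1-\eta(N).
\end{equation*}
In particular, every nonzero polynomial is invertible at $Y$ with probability at least $1-\eta(N)$.
\end{corollary}

To see this, split each $Y_j$ into its symmetric and skew-symmetric parts. These $2g$ matrices satisfy {\bf A1}--{\bf A2}. A factor $a_0+\sum_ja_jy_j$ of a full submatrix of $P$ becomes a stable pencil in which $a_j$ multiplies both parts of $Y_j$, a property preserved by equivalence. If it were skew, we would have $a_j^\trans=-a_j$ and $a_j^\trans=a_j$ for all $j\geq1$, and it would be constant. Hence $\nu=0$ for every factor.

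Corollary \ref{co:iid} covers matrices with independent entries having no atom of mass larger than $1-\varepsilon$. It also covers independent Hermitian matrices whose upper entries are independent and give mass at most $1-\varepsilon$ to every straight line of the complex plane, since a nontrivial equation $\alpha z+\beta\bar z=\gamma$ confines $z$ to such a line.

It remains to prove Theorem \ref{th:stable}. Write $m_n=\dim\ker L_n$. On $\mathcal G_n$, any linearly independent $x_1,\ldots,x_e\in\ker L_n$ with $e\leq k$ satisfy the assumption of Lemma \ref{lm:row} with $F=\CC^k$ and $s=\delta n$. Indeed, a relation $\sum_i\phi_i^\trans x_i(p)=0$ for $p\notin S$ says that $x=\sum_ix_i\phi_i^\trans$ is traceless outside $S$. Corollary \ref{co:G} with $y=0$ gives $x=0$, so all the $\phi_i$ vanish. The same applies to $L^\vee$, whose block row is $B(t)^\trans$. Therefore, on $\mathcal G_n$ and conditionally on the entries with indices in $[n]$,
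\begin{equation}
\label{eq:ranks}
\rank R(\xi)|_{\ker L_n}=\rank B(\xi)^\trans|_{\ker L_n^\trans}=\min(m_n,k)
\end{equation}
with probability at least $1-\eta(n)$. This pushes the corank down to a bounded value, as shown in Appendix \ref{anx:walk}.

\begin{lemma}
\label{lm:walk}
$\PP[m_{N-1}>k]\leq\eta(N)$.
\end{lemma}

A perturbation of bounded rank can now remove the remaining kernel. The last two lemmas describe the polynomial \eqref{eq:H}. They are deterministic, and are proved in Appendices \ref{anx:nonzero} and \ref{anx:spread}.

\begin{lemma}
\label{lm:nonzero}
Let $n=N-1$ be large, and suppose that $\mathcal G_n$ holds and $m_n\leq k$. There is a matrix $D_0$ of rank $\nu$ such that $\det M(t)$ is not identically zero when $D$ is replaced by $D+D_0$.
\end{lemma}

\begin{lemma}
\label{lm:spread}
Suppose that $\mathcal G_n$ holds, and let $D\in\CC^{k\times k}$ be arbitrary. If $\det M(t)$ has degree $d\geq1$, then at least $\delta n/d-2$ disjoint monomials of degree $d$ have nonzero coefficients in it.
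\end{lemma}

Take $n=N-1$ and condition on everything except $\xi=(\xi_{pN})_{p<N}$. By Corollary \ref{co:G} and Lemma \ref{lm:walk}, the assumptions of Lemma \ref{lm:nonzero} hold with probability at least $1-\eta(N)$. Let $\Phi$ be the nonzero polynomial it provides, which has degree at most $2k$. If $\Phi$ is constant, then $\Phi(\xi)\neq0$. Otherwise, Lemmas \ref{lm:spread} and \ref{lm:lo} give $\PP[\Phi(\xi)=0]\leq\eta(N)$.

When $\Phi(\xi)\neq0$, the matrix $L_N$ differs from an invertible matrix by a matrix of rank $\nu$, so $m_N\leq\nu$. The inequality $m_N\geq\nu$ always holds. Theorem \ref{th:stable} is proved.

\section{Application}
\label{sec:app}

\subsection{Commutators}
Let $Y_1,Y_2$ be independent matrices of independent uniform signs, and let $X_1,X_2$ be the adjacency matrices of two independent uniform random graphs on $N$ vertices. Each of the following holds with probability at least $1-\eta(N)$.
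\begin{itemize}
\item $Y_1Y_2-Y_2Y_1$ is invertible, by Corollary \ref{co:iid}.
\item $X_1X_2-X_2X_1$ is invertible for even $N$, and has rank exactly $N-1$ for odd $N$. Indeed, the coefficients of \eqref{eq:comm} span the $3\times3$ skew-symmetric matrices. They map a line onto a plane and a plane onto $\CC^3$, so this pencil is stable and skew, and Theorem \ref{th:stable} applies.
\item $X_1X_2+X_2X_1$ is invertible, by Remark \ref{rk:test} at the point $(I_N,I_N)$.
\item $Y_1Y_1^\trans-Y_1^\trans Y_1$ is invertible. It is a polynomial in the symmetric and skew-symmetric parts of $Y_1$. At the matrix with entries $\sqrt p$ in positions $(p,p+1)$ and zeros elsewhere, it equals $\diag(1,\ldots,1,1-N)$, so Remark \ref{rk:test} applies.
\end{itemize}

\subsection{Rational functions}
A \emph{rational expression} $f$ is a formula built from complex constants and the variables by sums, products and inverses. It is \emph{defined} at a tuple of matrices if all the inverses it calls for exist. The limit theorem of \cite{COL24} for the spectra of such expressions has this property as a hypothesis, which is verified there for absolutely continuous laws. We verify it, in probability, without a density.

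\begin{corollary}
\label{co:rat}
Let $Y$ be as in Corollary \ref{co:iid}. If $f$ is defined at some tuple of matrices, of any size, then $f$ is defined at $Y$ with probability at least $1-\eta(N)$. If $f$ also takes a nonzero value somewhere, then $f(Y)$ is invertible with probability at least $1-\eta(N)$. The constants depend only on $g$, $\varepsilon$ and the length of $f$.
\end{corollary}

We use the standard linear representation (see, e.g., \cite{COL24}). For every expression $f$ there are a square pencil $A$, of size $k$ bounded in terms of the length of $f$, and constant vectors $u,v$ such that, wherever $f$ is defined, $A$ is invertible and $f=u^\trans A^{-1}v$. At any such tuple $Z$ of size $m$,
\begin{equation*}
\rank A_f(Z)=km+\rank f(Z),\qquad A_f=\begin{bmatrix}A&v\\u^\trans&0\end{bmatrix}.
\end{equation*}
If $f(Z)\neq0$, then $A_f$ is full by \eqref{eq:upper}. By Corollary \ref{co:iid}, outside an event of probability $\eta(N)$, $f(Y)$ is then invertible as soon as it is defined. Now, at a tuple where $f$ is defined, every subexpression to be inverted takes a nonzero value. Applying the above to these subexpressions, from the innermost outwards, proves Corollary \ref{co:rat}.

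\section{Conclusion}
\label{sec:concl}
The theorems of Koml\'os and of Costello, Tao and Vu were extended to all noncommutative polynomials. As far as singularity is concerned, large matrices with independent nondegenerate entries behave like generic matrices of the same symmetry. For a full polynomial matrix, the only obstruction is the one already displayed by the commutator of two symmetric matrices of odd size. Two quantitative questions are not answered here. We expect the singularity probability to be exponentially small, whereas we only prove the bound $N^{-1/2+o(1)}$. Also, the argument is algebraic and gives no lower bound on the least singular value, which is part of what is asked in \cite{HAN26a}.

\appendices
\section{Proofs of the lemmas of Section \ref{sec:main}}

\subsection{Proof of Lemma \ref{lm:alg}}
\label{anx:alg}
Stability means that there are no nonzero subspaces $F,F'$ with $\dim F+\dim F'\geq k$ and $v'^\trans a_jv=0$ for all $v\in F$, $v'\in F'$ and $j\geq0$. This condition is invariant under duality. If $v\neq0$ is annihilated by $a_1,\ldots,a_g$, then $\dim L(\CC v)\leq1$, so $k=1$ and $L$ is constant. The same fact for $L^\vee$ gives $L^+\CC^k=\CC^k$. This proves (1).

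Next, we show that if $a_ju=wa_j$ for all $j\geq0$, then $u=w$ is a scalar matrix. Subtracting an eigenvalue of $u$ from both, we may assume $F=\ker u\neq0$. We have $LF\subset\ker w$, and ${\rm Im}\,w=L({\rm Im}\,u)$ has dimension at least $k-\dim F$. Thus $\dim LF\leq\dim F$, whence $F=\CC^k$ and $u=w=0$. An equivalence between two stable pencils is therefore unique up to a scalar.

Suppose that $\sigma_ja_j^\trans u=wa_j$ for all $j$, with $u,w$ invertible. Transposing gives $\sigma_ja_j^\trans w^\trans=u^\trans a_j$. By uniqueness, $(w^\trans,u^\trans)=\kappa(u,w)$, and so $\kappa^2=1$. The matrices $a_j'=u^\trans a_j$ satisfy $\sigma_ja_j'^\trans=wa_j=\kappa a_j'$. This proves (2).

Let $\mathcal L$ be one of the direct sums in (3). Let $\pi$ be the projection on one column, and $L'\in\{L,L^\vee\}$ the pencil acting on that column. For every subspace $F$,
\begin{equation}
\label{eq:proj}
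\dim\mathcal LF\geq\dim L'(\pi F)+\dim\mathcal L(F\cap\ker\pi).
\end{equation}
By induction on the number of columns, $\mathcal L$ shrinks no subspace. If (3) fails, the subspace in question contains a minimal nonzero $F$ with $\dim\mathcal LF=\dim F$. By \eqref{eq:proj}, the same equality holds for $F\cap\ker\pi$ and for $\pi F$. By minimality and stability, $\pi|_F$ is either zero or bijective onto $\CC^k$. In the second case it yields an equivalence between the restriction $F\to\mathcal LF$ and $L'$.

The columns with $\pi|_F\neq0$ thus carry equivalent pencils, so they all belong to the same one of the matrices $x,y$. By uniqueness, these projections are proportional. Hence $F=\{v\phi^\trans:v\in\CC^k\}$ in that matrix, for some $\phi\neq0$. This space contains a matrix of nonzero trace, a contradiction.

\subsection{Proof of Lemma \ref{lm:lo}}
\label{anx:lo}
We use the link between anticoncentration and average sensitivity, as in \cite{MEK16}. For $h:\{0,1\}^m\to\{-1,1\}$, let ${\rm Inf}_p(h)$ be the probability that flipping coordinate $p$ of a uniform point changes $h$. Kane \cite{KAN14} proved that if $h$ is the sign of a real polynomial of degree $d$ and $m>1$, then
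\begin{equation}
\label{eq:kane}
\sum_p{\rm Inf}_p(h)\leq\sqrt m\,(\log m)^{O(d\log d)}\,2^{O(d^2\log d)} .
\end{equation}

Write $\xi=(\xi_p)_{p\leq n}$, let $\xi'$ be an independent copy, and put $\Delta_p=\xi'_p-\xi_p$. Let $\omega$ be uniform on $\{0,1\}^n$ and independent of both. Then $(\xi_p+\omega_p\Delta_p)_p$ has the law of $\xi$, and $f(\omega)=\Phi((\xi_p+\omega_p\Delta_p)_p)$ has degree at most $d$ in $\omega$.

Each of the $r$ monomials defines a block $\{p_1,\ldots,p_d\}$. The coefficient of $\omega_{p_1}\cdots\omega_{p_d}$ in $f$ is a fixed nonzero multilinear form evaluated at $(\Delta_{p_1},\ldots,\Delta_{p_d})$. Applying {\bf A2} to one argument after the other, it is nonzero with probability at least $\varepsilon^d$, independently over the blocks. Outside an event of probability $e^{-cr}$, there are thus $r'=\lceil\varepsilon^dr/2\rceil$ blocks with a nonzero coefficient. Condition on $\xi$, $\xi'$ and the coordinates of $\omega$ outside these blocks.

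On the remaining cube, of dimension $dr'$, let $h=1$ where $f\neq0$ and $h=-1$ elsewhere. This is the sign of $|f|^2-\tau$ for small $\tau>0$, a real polynomial of degree at most $2d$. On any subcube spanned by one block, $f$ is not identically zero, because its mixed difference there is the above coefficient. If $f(\omega)=0$, the subcube through $\omega$ therefore has an edge along which $h$ changes. Hence, for each block, $\PP[f=0]\leq2^d\sum_{i\leq d}{\rm Inf}_{p_i}(h)$. Averaging over the $r'$ blocks and using \eqref{eq:kane} gives the result.

\subsection{Proof of Lemma \ref{lm:row}}
\label{anx:row}
We may assume $e\geq1$. Let $\Psi$ be a nonzero alternating $e$-linear form on $L^+F$, viewed as a homogeneous polynomial of degree $e$ on $(L^+F)^e$. Let $\widetilde\Psi$ be its polarization, a nonzero symmetric $e$-linear form on $(L^+F)^e$. Put $z_{pj}=\sigma_j(a_jx_1(p),\ldots,a_jx_e(p))$ and
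\begin{equation*}
\Phi(t)=\Psi(R(t)x_1,\ldots,R(t)x_e)=\Psi\Big(\sum_{p,j}t_{pj}z_{pj}\Big).
\end{equation*}
For distinct $p_1,\ldots,p_e$, the coefficient of $t_{p_1j_1}\cdots t_{p_ej_e}$ is $e!\,\widetilde\Psi(z_{p_1j_1},\ldots,z_{p_ej_e})$.

Let $\ell$ bound $\dim V$ and $\dim W$. By the assumption, we can extract successively $\lfloor s/\ell^2\rfloor$ disjoint sets of at most $\ell^2$ indices, on each of which the tuples $(x_1(p),\ldots,x_e(p))$ span $F^e$. On each such set, the $z_{pj}$ span $(L^+F)^e$. By multilinearity, any $e$ of these sets provide a monomial with a nonzero coefficient, with one index in each set. We obtain $\lfloor s/\ell^3\rfloor$ disjoint monomials, and Lemma \ref{lm:lo} concludes.

\subsection{Proof of Lemma \ref{lm:walk}}
\label{anx:walk}
Choose bases in which $L_n=\diag(I,0)$ and eliminate the identity block in \eqref{eq:M}. This gives
\begin{equation*}
\rank L_{n+1}\geq\rank L_n+\rank R(\xi)|_{\ker L_n}+\rank B(\xi)^\trans|_{\ker L_n^\trans}.
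\end{equation*}
Hence $m_{n+1}\leq m_n+k$ always, and $m_{n+1}\leq|m_n-k|$ under \eqref{eq:ranks}. Let $Z_n=\max(\lceil m_n/k\rceil-1,0)$. Then $Z_{n+1}\leq Z_n+1$ always, and $Z_{n+1}\leq\max(Z_n-1,0)$ under \eqref{eq:ranks}.

Start at $n_1=\lceil N/4\rceil$, where $Z_{n_1}\leq n_1$. All the events $\mathcal G_n$, $n_1\leq n<N$, hold outside an event of probability $Ce^{-cN}$. Call step $n$ \emph{faulty} if $\mathcal G_n$ holds and \eqref{eq:ranks} fails. Given the past, this has probability at most $\beta=\eta(N)$.

Suppose that all the $\mathcal G_n$ hold and $Z_{N-1}\geq1$. If $Z_n$ vanishes at some time, then more than half of the steps between its last zero and time $N-1$ are faulty. If it never vanishes, then among the $s=N-1-n_1$ steps at least $(s-n_1)/2\geq s/4$ are faulty. In both cases, for some $s\geq1$, at least $s/4$ of the last $s$ steps are faulty. This has probability at most $\sum_{s\geq1}2^s\beta^{\lceil s/4\rceil}\leq C\beta$.

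\subsection{Proof of Lemma \ref{lm:nonzero}}
\label{anx:nonzero}
We choose $t$ such that:
\begin{enumerate}
\item $M(t)$ has the largest possible rank;
\item $R(t)$ is injective on $\ker L_n$, and $B(t)^\trans$ is injective on $\ker L_n^\trans$;
\item $B(t)$ and $R(t)^\trans$ are injective.
\end{enumerate}
Each of these five requirements can be met. For the second item this follows from \eqref{eq:ranks}. For the third, take $t_{jj}=1$ for $j\leq g$ and all other variables zero, and use Lemma \ref{lm:alg}(1). Each requirement is then implied by the nonvanishing of a suitable nonzero minor, and the product of these five minors has degree at most $6k$. This product remains a nonzero polynomial when all variables outside one of its monomials are set to zero. We can thus choose $t$ supported on a set $S$ of at most $6k\leq\delta n$ indices $p$.

If $M=M(t)$ is invertible, then $\nu=0$ and we are done. Otherwise, take nonzero vectors $(x,u)\in\ker M$ and $(y,v)\in\ker M^\trans$, with $u,v\in\CC^k$. By the second item, $u$ and $v$ are nonzero. By the third, $x$ and $y$ are nonzero. Both $L_nx=-B(t)u$ and $L_n^\trans y=-R(t)^\trans v$ vanish outside $S$.

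We must have $(y,v)^\trans(\partial M/\partial t_{pj})(x,u)=0$. Otherwise a small change of $t_{pj}$ would make the Schur complement of a maximal invertible block of $M$ nonzero, and would increase the rank. That is,
\begin{equation*}
\sigma_jv^\trans a_jx(p)+y(p)^\trans a_ju=0,\qquad p\leq n,~j\geq1 .
\end{equation*}
The two terms are the traces of $x(p)(\sigma_ja_j^\trans v)^\trans$ and $y(p)(a_ju)^\trans$. Since $\mathcal G_n$ holds,
\begin{equation}
\label{eq:rel}
x(\sigma_ja_j^\trans v)^\trans+y(a_ju)^\trans=0 .
\end{equation}
Fix $j\geq1$ with $a_ju\neq0$. If $L$ is asymmetric, both terms of \eqref{eq:rel} vanish, which contradicts $y\neq0$. If $L$ is symmetric, then $M^\trans=M$ and we may take $(y,v)=(x,u)$. Then \eqref{eq:rel} reads $2x(a_ju)^\trans=0$, again a contradiction.

Hence $L$ is skew and $M^\trans=-M$. By \eqref{eq:rel}, every $(y,v)\in\ker M$ has $y$ proportional to $x$. A kernel vector is determined by its first component, so $\ker M$ is spanned by $(x,u)$. As $M$ has even rank, $kN$ is odd and $\nu=1$. Take $D_0=ww^\trans$ with $w^\trans u\neq0$. The matrix $\adj M$ is a nonzero multiple of $(x,u)(x,u)^\trans$, so the modified determinant is a nonzero multiple of $(w^\trans u)^2$.

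\subsection{Proof of Lemma \ref{lm:spread}}
\label{anx:spread}
Write $\Phi=\det M$ and $\partial_{pj}=\partial/\partial t_{pj}$. Let $A,A'\in(\CC^{k\times k})^n$ be the upper right $kn\times k$ blocks of $\adj M$ and $\adj M^\trans$, and let $E$ be the lower right block of $\adj M$. These are polynomials in $t$. When $L_n$ is invertible, $A=-\det(L_n)\,QB\adj\widehat H$, so $A$ and $A'$ are the resolvent vectors of \eqref{eq:H}, written in a form which also makes sense for singular $L_n$. Jacobi's formula and the identity $M\adj M=\Phi I$, together with its analogue for $M^\trans$, give
\begin{equation}
\label{eq:jac}
\partial_{pj}\Phi=\sigma_j\tr(A(p)a_j)+\tr(A'(p)a_j^\trans),\qquad L_nA=-BE,\qquad L_n^\trans A'=-R^\trans E^\trans .
\end{equation}

Fix $j$ and $(p_2,j_2),\ldots,(p_d,j_d)$, not necessarily distinct. Let $\partial$ denote $\partial_{p_2j_2}\cdots\partial_{p_dj_d}$ followed by evaluation at $t=0$. Put $x=\sigma_j(\partial A)a_j$ and $y=(\partial A')a_j^\trans$. Every monomial in block $p$ of $BE$ or of $R^\trans E^\trans$ contains one of the variables $t_{p1},\ldots,t_{pg}$. By \eqref{eq:jac}, $L_nx$ and $L_n^\trans y$ therefore vanish outside $\{p_2,\ldots,p_d\}$, and
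\begin{equation*}
\partial_{pj}\partial_{p_2j_2}\cdots\partial_{p_dj_d}\Phi=\tr x(p)+\tr y(p),\qquad p\leq n,
\end{equation*}
the left-hand side being a constant. If it is nonzero for at most $\delta n-d$ values of $p$, then $x+y=0$ by $\mathcal G_n$, and it is zero for all $p$. By symmetry of the derivatives, the same holds for each of the $d$ indices. Thus, in a nonzero derivative of order $d$, any one index $p_i$ can be given more than $\delta n-d$ values while the derivative remains nonzero.

Let $T\subset[n]$ with $|T|\leq\delta n-2d$. Starting from any nonzero derivative of order $d$, we move $p_1,\ldots,p_d$ in turn to distinct indices outside $T$. This produces a monomial of degree $d$ with distinct indices and a nonzero coefficient, which avoids $T$. Repeating this, with $T$ the set of indices already used, gives at least $\delta n/d-2$ disjoint monomials.

\end{document}
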